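# Reconstruction of large planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Reconstruction Conjecture for planar graphs. The main result is that every sufficiently large planar graph is determined up to isomorphism by its vertex-deleted subgraphs. Nothing is assumed about connectivity, degrees or faces. The proof combines subgraph counting, the decomposition into 3-connected components, and the rigidity of spherical maps.

**Keywords:** planar graph, reconstruction, 3-connected component, spherical group.

**MSC2020 classification:** primary 05C60, secondary 05C10.

## 1. Introduction

The *deck* of a graph G is the multiset of isomorphism types of its *cards* G−v. A graph is *reconstructible* if every graph with the same deck is isomorphic to it. Kelly and Ulam conjectured in the 1940s that every graph with at least three vertices is reconstructible. We consider a long-standing special case:

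> *Is every planar graph reconstructible?*

**Earlier results.** Trees and disconnected graphs are reconstructible (Kelly [12]). So are separable graphs without endvertices (Bondy [5]), outerplanar graphs (Giles [8]) and maximal planar graphs (Fiorini and Lauri [14]). McKay [16] checked all graphs with at most 13 vertices. Bérczi [3] recently attacked the planar case by computer experiments. Bilinski, Kwon and Yu reconstructed certain 5-connected planar graphs and proved that planarity is recognizable.

**Theorem 1.1** (Bilinski, Kwon, Yu [4]). *A graph with the same deck as a planar graph is planar.*

**Our result.** We prove in Theorem 8.2 that *all but finitely many planar graphs are reconstructible*. The proof uses compactness and gives no explicit threshold. The question for planar graphs below the threshold remains open.

The proof has three ingredients. The first is counting. We use finite differences and inclusion–exclusion in the manner of Müller and Nash-Williams (see [6]) and of Groenland, Johnston, Scott and Tan [10].

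The second is the decomposition into 3-connected components. We ask where in the decomposition tree the vertices of a large counterexample accumulate, and we exclude each possibility. The usual remaining ambiguity is a flip at a 2-cut. It is ruled out by the structure of stabilizers in spherical groups.

The third is a continuation argument inside large 3-connected components. Isomorphisms of different cards cannot agree too often. This forces a periodic region, which we analyse directly. The linear algebra in this step is related to the work of Godsil and McKay [9], and the sign argument to that of Tutte [20] and van der Holst [11].

## 2. Graphs

**Decks.** Let G and H be non-isomorphic planar graphs on n vertices with the same deck. Both are connected. Their roles are symmetric, and Y denotes either of them. Fix a bijection v ↦ v′ and isomorphisms σ_v: G−v → H−v′. We say that v′ is adjacent to a vertex a of G if it is adjacent to σ_v(a).

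**Lemma 2.1** (Kelly; see [6]). *A graph with fewer than n vertices has equally many induced embeddings, and equally many injective homomorphisms, into G and into H.*

Hence G and H have equally many edges, and there is no injective homomorphism G → H. The vertices v and v′ lie on equally many cycles of each length less than n. Their neighbours have the same multiset of degrees [6].

**Decomposition.** Each block has a *Tutte tree* [21]. Its nodes are *torsos*, which are cycles or 3-connected, and *Tutte pairs*, which are 2-cuts crossed by no other 2-cut of the block.

The *limbs* of a torso T are the components of G−V(T). Each is attached at a *position*, that is, a vertex or an edge of T. The *bundle* at a position consists of its limbs and of the corresponding edge of G, if present. A *thread* is a path whose inner vertices have degree 2. A position is *active* unless its bundle is empty or is one thread joining its two ends.

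By the theorems of Whitney and Mani, the automorphisms of a 3-connected planar graph act as isometries of the sphere. We use the following consequences; see [13, Section 6].

**Lemma 2.2.** *In a 3-connected planar graph, at most two automorphisms fix three given vertices. An edge stabilizer embeds in C₂×C₂. An automorphism reversing an edge is a uniquely determined reflection or half-turn, and a half-turn fixes at most two positions.*

We also need Marx's anti-isolation lemma.

**Lemma 2.3** (see [18]). *Let K₁,…,K_N be connected vertex sets with a common vertex, each with at most d boundary edges. If each K_i has a vertex lying in no other K_j, then N is bounded in terms of d.*

**Large graphs.** Suppose that there are infinitely many pairs G, H. From now on, G, H and n denote their ultraproducts, as in [7]. Theorems about finite graphs hold for *internal* objects, that is, for ultraproducts of finite objects. The word *finite* keeps its ordinary meaning.

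Let μ be the Loeb measure extending |A|/n. A set is *null* if it has measure 0, and *macroscopic* if it has positive measure. A macroscopic set contains a macroscopic internal set, and a countable internal set is finite. A *hub* is a vertex of infinite degree. The hubs form a null set. A *macroscopic cut* is the neighbourhood, of size at most 2, of a connected set whose measure is strictly between 0 and 1.

The vertices can accumulate in the following ways.

- The *dust* at a set X with |X| ≤ 2 is the union of the null components of G−X whose neighbourhood is X. We say that G *has dust* if some such union is macroscopic.
- The *mass* of a torso is the measure of its vertices together with its null limbs. A torso of positive mass is an *atom*. It is *rigid* if it is 3-connected, and *cyclic* otherwise.
- Let P be a path in the block tree or in a Tutte tree, and project each vertex of G to its nearest node on P, breaking ties consistently. The vertices in null fibres are *spread along* P. If they form a macroscopic set, P is a *1-chain* or a *2-chain*, respectively.

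For ε > 0, the nodes having no branch of measure above 1−ε form a union of finitely many paths. Consequently, if there is no dust, chain or cyclic atom, then almost no vertex lies in a macroscopic cut. If there is no rigid atom either, then almost every vertex lies in macroscopic limbs of arbitrarily small measure.

## 3. Elements of counting

A *patch* is a pair (G[N[U]], U), considered up to isomorphism.

**Lemma 3.1.** *Every patch with at most n/10 vertices occurs equally often in G and in H.*

*Proof.* Consider the pairs U ⊆ W in Y for which (Y[W], U) has the given type. Put m = n−|W|. Let N_j(Y) count the pairs for which exactly j vertices outside W have a neighbour in U.

By Lemma 2.1, the sum $\sum_j\binom ji N_j(Y)$ is independent of Y for each i < m. Hence
$$N_j(G)-N_j(H)=c(-1)^j\binom mj$$
for an integer c. If c ≠ 0, one of the graphs has at least 2^{m−1} such pairs. But there are at most $\binom n{\lfloor n/10\rfloor}2^{n/10}<2^{0.6n}$ pairs. So c = 0, and N₀(G) = N₀(H). ∎

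Let Y_D be the subgraph induced by the vertices of degree at most D. Inclusion–exclusion over finite patches gives the following.

**Corollary 3.2.** *For finite D, every finite rooted ball occurs equally often in G_D and in H_D.*

**Lemma 3.3.** *Let L₁,…,L_k be components of G−X, and let B = G−⋃L_i. As φ ranges over the injective homomorphisms from B to G and to H, the restriction φ|X takes more than k values.*

*Proof.* Suppose that all its values are among ψ₁,…,ψ_k. Let f_i(ψ) count the homomorphisms from G[L_i∪X] extending ψ. For both choices of Y,
$$\sum_{\varphi:B\to Y}\ \prod_{i=1}^k\bigl(f_i(\varphi|X)-f_i(\psi_i)\bigr)=0 .$$
Expand the product. Maps whose image has fewer than n vertices contribute equally for G and H, by Lemma 2.1. The remaining maps contribute |Aut G| for G and 0 for H, a contradiction. ∎

**Lemma 3.4.** *Neither graph has dust.*

*Proof.* Let X have dust of measure δ > 0. Obtain B by deleting k of its null components, and let φ: B → Y be an injective homomorphism.

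Up to a null set, all dust of Y comes from dust of B, so the total measure of dust in Y is at most that in G. The graph H has dust by Lemma 2.1, so the reverse inequality holds too. Hence almost all of the dust at X is mapped to dust of Y, necessarily at sets containing φ(X).

At most 2/δ vertices of Y lie in sets whose dust has total measure at least δ. So φ|X takes a number of values bounded independently of k. This contradicts Lemma 3.3. ∎

## 4. Strings

Let Z be a set of at most two hubs. A *string* is a path or a cycle in G−Z all of whose vertices have degree at most 2 in G−Z. An end of degree 1 is *free*. We read a string as a word, the *letter* of a vertex being its neighbourhood in Z. The reverse of a word q is q̃.

**Lemma 4.1.** *Suppose that v and its two neighbours on a string each have exactly two non-hub neighbours. Then v′ has exactly two non-hub neighbours, and each of them has exactly one non-hub neighbour in G−v.*

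*Proof.* The first assertion follows from the degrees of the neighbours. For the second, compare the degree sequences of G_D and H_D for large D. ∎

**Lemma 4.2.** *If q = tcr, where c is a letter, and q̃ = tc r̃, then q̃ = q.*

*Proof.* We have r̃ c t̃ = tc r̃, so q̃ has period |t|+1. Thus q and q̃ have this period, and both begin with tc. ∎

**Lemma 4.3.** *Neither graph has a macroscopic string.*

*Proof.* First let s be a maximal macroscopic string that is a path, and write s = xvq. The maximal strings of H have only countably many measures. So for almost every v, the parts x and q lie in one string of H. By Lemma 4.1, that string is
$$xcq,\qquad xc\tilde q,\qquad \tilde xcq\qquad\text{or}\qquad qcx,$$
where c is the letter of v′. Pass to a macroscopic set of vertices v having the same alternative, the same c, the same oriented target string and the same map on Z.

In the first alternative, comparing two vertices shows that c is the letter of v, so H ≅ G. In the next two, comparing three vertices gives the equation of Lemma 4.2, and again H ≅ G.

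In the last alternative, comparing two vertices at finite distance shows that the cyclic word sc has a finite period. Repeat the argument with the macroscopic set of those v that have the same phase as the appended letter. If the last alternative occurs again, periodicity forces the same c. Then qcx = s, so H ≅ G.

We may now assume that all maximal macroscopic strings in both graphs are cycles. Then v′ closes up the cycle broken at v, and only its letter can change. A change from {h} to {h′} requires deg h = deg h′+1, so only one letter can change. If almost all vertices of the cycle have this letter, the change would alter the number of triangles through v. Hence some v keeps its letter, and H ≅ G. ∎

## 5. Active positions of atoms

Call a nonempty set R *removable* if G−R is connected and R lies in finitely many null sets U with the following property: |N(U)| ≤ 2, and the vertices of N(U) remain joined in G[N[U]]−R.

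**Lemma 5.1.** *Let R be removable. Every injective homomorphism G−R → Y induces a mass-preserving bijection between the rigid atoms, and isomorphisms between their torsos. If R is finite and neither graph has a 1-chain, it also induces a mass-preserving bijection between the cyclic atoms.*

*Proof.* Each rigid atom survives in G−R as a subdivision. It is mapped into a rigid atom with at least the same mass and at least as many edges. By Lemma 3.1, H also has a removable set, so Lemma 2.1 gives such maps in both directions.

Consider the atoms in order of decreasing mass. Each mass occurs finitely often, so the maps are mass-preserving bijections. Comparing the total numbers of edges for each mass shows that corresponding torsos are isomorphic.

A cyclic atom of Y restricts to part of a cyclic atom of G−R, since otherwise it would yield a 1-chain. The same argument by decreasing mass applies. ∎

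Let T be an atom. The *star* of x ∈ V(T) consists of the positions containing x. Suppose that this star has an active position with a null bundle. In this bundle choose a vertex v_x, off a fixed shortest path between its ends, such that all remaining pieces stay attached to x. A vertex farthest from x and from the interior of that path will do.

Below, each induced embedding will determine a *frame*, which records the image of T. A frame is *exact at x* if it takes the star of x to a star with isomorphic bundles.

**Lemma 5.2.** *Let x₁,…,x_k be such vertices, pairwise non-adjacent in T. There is a frame inexact at every x_i, which comes from an induced embedding of G−I into G or H for some I ⊆ {v_{x₁},…,v_{x_k}}.*

*Proof.* Consider an embedding whose frame is exact at x_i. The contents of the star are mapped into the target star, and at most one vertex there remains unused by them. This vertex cannot be the image of a foreign limb, because it would then form a component not attached to the image of x_i.

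So the number of embeddings with this frame factors at x_i. Adding v_{x_i} to I multiplies it by a number λ_i > 0 depending only on the star. Consequently, such frames contribute nothing to
$$\sum_I \operatorname{emb}(G-I,Y)\prod_{v_{x_i}\in I}(-\lambda_i)^{-1}.$$
By Lemma 2.1, the values of this sum for G and H differ by |Aut G|. ∎

**Lemma 5.3.** *A rigid atom has finitely many active positions, each with finitely many limbs.*

*Proof.* The frames are the isomorphisms from T given by Lemma 5.1. There are finitely many target atoms.

Suppose that the number N of vertices incident with active positions is infinite. By planarity, at least cN of them have null active bundles and are pairwise non-adjacent, where c > 0 is real. Apply Lemma 5.2 with k = 4.

An embedding misses at most four vertices of Y. A limb of the target containing none of them is a limb of G−I with the same attachments. Hence each frame is inexact at boundedly many vertices. In particular, the target has N+O(1) vertices incident with active positions. Among a sufficiently large fixed set of such vertices of T, three are mapped to such vertices. By Lemma 2.2 there are O(N³) frames. They cannot account for $\binom{cN}4$ quadruples.

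Now suppose that a position X has infinitely many limbs. Delete k null ones. By Lemma 5.1, every injective homomorphism of the remainder takes X into an active position of one of finitely many atoms. For large k this contradicts Lemma 3.3. ∎

**Lemma 5.4.** *If neither graph has a 1-chain, then neither has a cyclic atom.*

*Proof.* Consider the cyclic atoms of a fixed mass in G and H. Choose T to minimize the length ℓ of a shortest cycle going around it, and then to maximize the size s of its largest limb.

An embedding of G−I takes a shortest cycle around T to a cycle around the target atom, and this cycle is again shortest. The frame is the resulting isometry of cycles of length ℓ. A limb of size s disjoint from I is mapped onto a limb of size s. So there are O(N) frames, where N is the number of positions of T carrying such a limb.

A frame can be inexact only next to I, next to the neighbours of the missed vertices, and along arcs absorbed into a target limb containing a missed vertex. There are boundedly many such arcs. Each carries at most s vertices and none of the mass of T.

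If N is infinite, take Ω(N) pairwise non-adjacent vertices x at null bundles with a limb of size s. If N is finite, take a large finite number of vertices x separated by arcs of positive mass. These exist by Lemma 4.3. In both cases, each frame is inexact at boundedly many chosen vertices, and there are too few frames for Lemma 5.2 with k = 2. ∎

## 6. Chains

Let κ = 1 if one of the graphs has a 1-chain, and κ = 2 otherwise. In the second case there are no cyclic atoms. Suppose that G has a κ-chain.

### 6.1. Comparing cards along a chain

Choose cuts X₁, X₂, … along the chain, from left to right, with a macroscopic set spread between any two of them. Their number is finite but arbitrarily large. Let D_j be the component of G−X_j containing the right end. We may assume that the measures of the D_j differ by a factor less than 2. We may also assume that any two cuts intersect in the same set Z, where |Z| < κ. The part between two cuts is a *segment*.

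A vertex is *quiet* if it projects to the middle of a long finite run of nodes with null fibres.

**Lemma 6.1.** *If v is quiet, then v′ does not have neighbours on both sides of a segment not containing v, within the component of G−Z containing the chain.*

*Proof.* Let m(Y) be the total measure spread along κ-chains. Deleting a quiet vertex does not change m, and adding a vertex cannot increase it. By Lemma 3.1, H contains a copy of a short segment, and hence a quiet vertex. So m(G) = m(H).

A bypass through v′ would stop the vertices spread in the segment from being spread along a κ-chain. Indeed, a separation splitting them would have to cut the resulting ring twice. This is impossible for κ = 1, and for κ = 2 it would exhibit a cyclic atom. ∎

Choose a quiet vertex, called a *site*, in each segment. We require that either its deletion disconnects no component of G−Z, or v′ attaches in its own segment. Apart from boundedly many j, the map σ_v takes X_j to a cut vertex or a Tutte pair of H, and D_j corresponds to one of its components.

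There are boundedly many possibilities for this cut and component. Indeed, the image of Z lies in all cuts of a chain of fixed positive measure, which leaves boundedly many choices. Once this image is given, the size of the component takes boundedly many values. Finally, only boundedly many cut vertices and Tutte pairs have a component of a given macroscopic size whose complement is macroscopic.

By Ramsey's theorem, we may therefore thin out the cuts and sites, keeping them alternating, so that the following hold.

- All sites to the right of X_j give the same map on X_j and the same component D_j^L.
- All sites to its left give the same map on X_j and the same component D_j^R.
- Either every v′ attaches in its own segment (the *local* case), or no v′ attaches between the first and the last cut.

Put d_L = |D_j^L|−|D_j| and d_R = |D_j^R|−|D_j|. Let α be the total size of the other components of G−Z that v′ joins to the chain. In the local case (d_L, d_R) = (α, 0). Otherwise d_R = d_L+1. The sets D_j^L and D_j^R are nested, since each occupies more than half of D_{j−1}^L.

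If d_L = d_R and the two maps on X_j agree, we can combine a site on the right with a site on the left. This gives an isomorphism G → H.

**Lemma 6.2.** *We have κ = 2 and Z = ∅.*

*Proof.* Otherwise the chain has cut vertices z_j in G−Z. By Lemma 4.3, each segment contains a quiet vertex off a fixed shortest path along the chain in G−Z. Choose as the site such a vertex that is not a cut vertex of G−Z.

Write z_j^L and z_j^R for the two images of z_j, and measure distances after deleting the image of Z. Then
$$\operatorname{dist}(z_j^L,z_{j+1}^R)\le\operatorname{dist}(z_j^L,z_{j+1}^L),$$
with equality in the non-local case. If d_L > d_R, then z_{j+1}^R lies strictly beyond z_{j+1}^L, contrary to the inequality. If d_L < d_R, it lies strictly before it, contrary to the equality. So d_L = d_R, the maps agree, and G ≅ H. ∎

Now choose the sites in Tutte pairs. We can arrange that deleting a site leaves a cut vertex with a branch whose measure is not the measure of any branch at a cut vertex of H. Then v′ must bypass this cut vertex, and we are in the local case.

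So d_L = d_R, and the two maps on each X_j differ by a swap. Comparing them on a segment gives an automorphism τ of the segment which swaps both boundary pairs. A *twist* of a segment is an automorphism fixing one boundary pair pointwise and swapping the other. A twist would let us combine the maps into an isomorphism G → H. Hence no subsegment has a twist, and τ swaps every Tutte pair along this part of the chain.

### 6.2. Twists

We now work inside this symmetric part. We add an edge on each boundary pair of a segment M. A vertex v *absorbs* if, for some segment M containing it, there is an isomorphism π: M−v → M−v″ fixing the left boundary pair and swapping the right one.

**Lemma 6.3.** *Every segment along which a macroscopic set is spread has a quiet vertex that does not absorb. This vertex lies in a Tutte pair of the kind just used, or is not a cut vertex.*

*Proof.* Take such a Tutte pair X = {x,y} in the middle of a long run of null fibres. Suppose that x absorbs.

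Comparing the sizes of the left components gives {v″, π(y)} = X. If v″ = y, restrict π to the left component of M−X. If v″ = x, restrict τπ to the right component. By symmetry, we obtain an automorphism β of the left component which fixes the left boundary pair and takes N(y) to N(x).

Let T be the torso immediately to the left of X, and let {p,q} be its other pair on the chain. As there are no twists, β fixes pointwise a pair {p₀,q₀} separated from X only by T and possibly one cycle torso.

*Case 1: T is a cycle.* We may take {p₀,q₀} = {p,q}. Then β preserves the two strands of T, so it cannot take N(y) to N(x).

*Case 2: τ acts on T as a reflection.* Let A be the adjacency matrix of the part between {p₀,q₀} and X, with X deleted. For large λ put
$$h=(\lambda-A)^{-1}(e_{p_0}-e_{q_0}).$$
The function h is invariant under β and changes sign under τ. Hence its sum over N(x) is zero.

On the other hand, h vanishes on the mirror. The open half of T containing x is connected, since T is 3-connected. After eliminating the limbs from the linear equations, the maximum principle shows that h has one sign on this half, and that its sum over N(x) is nonzero. This is a contradiction.

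*Case 3: τ acts on T as a half-turn.* Let K consist of T−X and the bundles at all positions not contained in X or in {p,q}. Colour its vertices by adjacency to x and to y. We may realize τ on K+pq as a half-turn without fixed vertices. It exchanges the colours.

The nodes fixed by τ in the Tutte tree of the block of pq form a path, the *axis*. It ends in a 3-connected torso or in two parallel components exchanged by τ, unless the block is a single edge. Regard each of these two components, and each strand of a cycle on the axis, as one position. Then τ acts freely on the *side positions*, those not on the axis.

An automorphism γ of the torsos on the axis which fixes p and q satisfies γ² = 1 and commutes with τ, by Lemma 2.2. If no side position is active, β restricts to such an automorphism. It then exchanges the colours and gives a twist, which is impossible.

So some side position is active. Choose v in its bundle as in Section 5. If the bundle has a single limb, choose v so that this limb stays connected. Suppose that v absorbs.

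The graph M−v has two disjoint paths between the boundary pairs, so M−v″ has them too. If v″ were in the left component of M−{p,q}, the image of that component would have to contain what remains of it, together with p and q. This is impossible by size. The same holds on the right. After permuting isomorphic components, π therefore gives an induced embedding K−v → K which fixes p and q and exchanges the colours.

This embedding preserves the axis. We see this node by node: a 3-connected torso is mapped onto itself by counting edges, and the opposite edge of a cycle is determined by distances. Let γ be the induced automorphism. Call a side position ω *defective* if γ does not extend to a colour-exchanging isomorphism from its bundle to the bundle at γω. The defective positions are permuted by γ and τ. If there is one, choose ω with a bundle at least as large as that at γω. The same then holds for τω.

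If ω is an edge position, one of ω and τω does not contain v. Its bundle is mapped into the target bundle, hence onto it, a contradiction. So no edge position is defective.

If ω is a vertex position, each of ω and τω either contains v or loses a limb to the edge position containing v″. Such a loss requires v to be in an edge position. Then γω and γτω are the two ends of one side position. This happens only for the two final parallel components, where the choice of v leaves room for v″ alone.

Thus no position is defective, and γ extends to a twist. This contradiction shows that v does not absorb. ∎

**Theorem 6.4.** *Neither graph has a chain or a cyclic atom.*

*Proof.* Repeat the Ramsey argument in the symmetric part, with the sites of Lemma 6.3.

In the non-local case, two images of a Tutte pair have components differing by one vertex. They have the form {a,b} and {a′,b}. The symmetry of H corresponding to τ swaps a and b, and takes {a′,b} to a cut crossing it. This is impossible for a Tutte pair.

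In the local case, either G ≅ H or the two maps on each cut differ by a swap. In the latter event, σ_w⁻¹σ_v shows that a site v absorbs, where w is a site farther right. So there are no chains, and Lemma 5.4 excludes cyclic atoms. ∎

## 7. Rigid atoms

Suppose that G has a rigid atom. Let S be its torso, with every inactive edge replaced by its thread. By Lemma 5.3, S is macroscopic and G is obtained from it by attaching finitely many limbs. We *mark* the active edges, and the non-hub vertices that carry limbs.

### 7.1. Galaxies

The *flags* of the spherical map S are its incident vertex–edge–face triples. They form a cubic planar graph with a proper 3-edge-colouring. A *galaxy* is a class of flags at finite distance from each other. Let M be the map traced by a galaxy, and let M° be its graph with the hubs deleted. Almost every galaxy is unmarked and has the following properties.

- **(G1)** It is amenable and has one or two ends.
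- **(G2)** A prescribed measurable set which meets it accumulates at each end. The flags around a hub, and those along an infinite face, also run to each end.
- **(G3)** No face contains two hubs. No infinite face contains a hub. No vertex of degree at least 3 lies on two infinite faces.

Property (G1) follows from planar separators [15] and the theory of unimodular graphs [1]. Property (G2) is the mass transport principle. For (G3), the numbers of hubs and of infinite faces are o(n). By planarity and 3-connectivity, so is the number of the listed incidences.

It follows that M° is a component of G minus its hubs, and has the same ends as the galaxy. Call v *proper* if M°−v is connected. If no vertex is proper, then M° is a two-way infinite string.

**Lemma 7.1.** *Almost no galaxy is a string with at most one hub.*

*Proof.* Let v lie on such a string, between a and b. Suppose that v′ is adjacent to both. If v is adjacent to the hub, the length of a shortest cycle through v forces v′ to be adjacent to the same hub. So G ≅ H.

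Otherwise, by Lemma 4.1, the part of the maximal string on one side of v remains as a tail in H. The subgraph σ_v(S−v)+v′ has finitely many branches that are not threads, and finitely many limbs are attached to it. By Theorem 6.4, a macroscopic part of it lies in an atom of H. So the tail is reached from an atom by a path in the decomposition which has finitely many side branches other than threads.

There are only countably many such tails in H. Hence the distance from v to an end of its maximal string lies in a fixed countable set. By (G2), the set of such v is null. ∎

In this section, a *site* is a proper vertex or a vertex on a string galaxy with two hubs. The sites form a macroscopic set.

**Lemma 7.2.** *For almost every site v, there is a macroscopic connected set K_v of flags such that:*

1. *K_v has finite boundary and contains an end of the galaxy of v;*
2. *σ_v maps K_v into the flags of an atom of H, preserving coloured adjacency;*
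3. *the boundary of K_v lies in the galaxy of v, at marks, at places where (G3) fails, or at attachments of the bridge containing v′.*

*Such a set exists at every end that lies in a macroscopic torso of S−v.*

*Proof.* A 2-cut of S−v which does not merely cut off a thread has its vertices on two faces at v. Suppose that v is proper. These faces cannot both be infinite or contain hubs, since a curve through them would show that v is a cut vertex of M°. So one vertex of the cut is a non-hub on a finite face at v. It follows that S−v has finitely many torsos, and that each infinite 3-connected torso meets the galaxy and contains one of its ends. For a string site the same holds, because the only cut with two infinite sides is the pair of hubs.

Take a macroscopic torso, subdivided as in S−v. By Whitney's theorem, σ_v preserves its embedding. Discard the null set of those v for which v′ lies in a macroscopic cut or in a null active limb of an atom. Then ordinary edges are mapped to ordinary edges of an atom of H.

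Let f be the face containing v, and f′ the face containing the bridge of v′. Flag adjacencies can change only at marks, at finitely many corners of f and f′, and at the finitely many new virtual edges, which lie on f. Delete these flags, and let K_v be the component containing the given end.

The dual of the torso stays connected after deleting f and f′, and every other face has at most one new virtual edge. So K_v is macroscopic unless it reaches a mark.

Suppose that K_v is null and reaches a mark for a macroscopic set of sites. We may assume that these sets share a flag and have boundaries of bounded size. Randomly chosen sites then give arbitrarily many sets K_v, each with a flag near v lying in none of the others. This contradicts Lemma 2.3. ∎

### 7.2. Continuation

A galaxy is *periodic* if its automorphism group has finitely many orbits.

**Lemma 7.3.** *The following holds for almost every proper v, and for every proper v in a periodic galaxy satisfying (G1)–(G3). No induced embedding σ: G−v → H agrees on an end with an isomorphism θ from the galaxy of v onto an unmarked galaxy of H.*

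*Proof.* Suppose that it does, and put π = θ⁻¹σ on M−v. It fixes the hubs and a tail of one end, which we call the left end.

The map π cannot take M°−v onto M°, as one sees by counting vertices in balls about a fixed vertex. So its image is a component of M°−v″, where θ(v″) is the vertex missed by σ. Any other component is finite. It would be a finite component of G minus its hubs which disappears in H, contrary to Corollary 3.2. Thus π is an isomorphism M−v → M−v″.

Suppose that π fixes the boundary of a finite set U containing v and v″, and maps U−v into U. Using θ on U and σ elsewhere then gives G ≅ H. This settles the one-ended case.

In the two-ended case, consider the minimum vertex cuts between the ends of M°. Measure the size of a left side relative to a fixed one. Only finitely many of these cuts meet a given finite set [19], so there are finitely many of each size s. Let X_s be their join in the lattice of minimum cuts. For large s, the map π preserves X_s. If it fixes X_s pointwise, we are done as above.

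Call v *exceptional* if it admits such a π moving a vertex of X_s for all large s. We show that a galaxy has finitely many exceptional vertices. By (G2), or by periodicity, it then has none.

Suppose that it has many, with the same left end. Fix X = X_s far to the right of them. Contract a finite connected set containing all right neighbours of X to one vertex r. Let J be the resulting planar minor of S. Each π, restricted to the left side and to X, extends by the identity to an isomorphism J−v → J−v″. All moved vertices lie in a finite set U ⊆ M°.

For large λ, let R = (λ−A_J)⁻¹ and p(a) = (R_{za})_{z∉U}.

**Claim.** *For distinct a, b ∈ U, the vectors p(a) and p(b) are not proportional.*

Otherwise some f = R(e_a−ce_b) ≠ 0 is supported in U. Call a and b the sources. By the maximum principle, each component of {f>0} and of {f<0} contains a source. A zero of f adjacent to the support is a source or is adjacent to both signs.

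Take a branch vertex z far to the left. Suppose that three paths from z to the neighbourhood of the support are disjoint apart from z. If both signs occur, we obtain a K₃,₃ minor. If only one occurs, we obtain more than two sources. So at most two vertices separate the support from z.

If r is not one of them, the support lies in a thread of S. If r is one of them, Menger's theorem shows that the separated part contains at most one vertex of X, and it is again a thread. The two zeros bounding the support in this thread are sources, and so is some vertex of the support. This contradiction proves the claim.

The resolvent of J−v has entries R_{ab}−R_{av}R_{vb}/R_{vv}. Comparing the entries outside U shows that p(v) and p(v″) are proportional, so v″ = v. Comparing the entries in the rows outside U then gives
$$p(\pi a)-p(a)\in\operatorname{span}p(v).$$
Two exceptional vertices have maps taking the same a ∈ X to the same b ≠ a. By the claim, their vectors are independent. So p(a) = p(b), contrary to the claim. ∎

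**Lemma 7.4.** *After discarding a null set of sites, the following holds. In an internal family of sets K_v with boundaries of bounded size, a pair (a, σ_v(a)) with a ∈ K_v occurs for only finitely many v.*

*Proof.* Suppose that one pair occurs infinitely often. Choose many of these sites in distinct galaxies, so that no chosen galaxy meets the boundary of the set K_w of another chosen site w.

Apply Lemma 2.3 to the graphs of the maps σ_v|K_v, inside the product of the two flag graphs. It gives v ≠ w such that σ_w agrees with σ_v at a flag in the chosen end at v. Then σ_w is an isomorphism on the whole galaxy of v and agrees with σ_v on that end. For proper sites this contradicts Lemma 7.3.

Let v be a string site, with the chosen end on its left. Then v′ is adjacent to the left neighbour of v and has the letter of v. Its other non-hub neighbour is not the right neighbour of v, since G ≇ H. So it is a free end e of a string with the same two hubs. There are finitely many such ends, since each lies on a face with both hubs and S has finitely many limbs.

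We discard in advance the sites whose distance to an end of their own maximal string equals the length of one of these strings. By Ramsey's theorem, we may also assume that the chosen sites either do not affect one another's strings, or lie on one string and have the same e and the same letters.

Now describe the maximal string of H through v′ using both σ_v and σ_w. If e lies on another string, or is the left end of the string of v, the two descriptions give different lengths or shapes. If e is the right end, they can agree only when the word after v is a palindrome, either directly or by Lemma 4.2. Then G ≅ H. ∎

### 7.3. Periodic regions

**Lemma 7.5.** *There are a periodic galaxy M and a connected macroscopic set Ω of flags with finite boundary, such that every galaxy inside Ω is isomorphic to M.*

*Proof.* Take a macroscopic internal set of sites with |K_v| ≥ εn and at most d boundary edges. Let w(a) be the proportion of these sites with a ∈ K_v. The sum of |w(a)−w(b)| over adjacent flags is at most d, and the sum of w is at least εn. So for some real η > 0, the set Λ = {w>η} is macroscopic and has finite boundary.

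Apart from finitely many galaxies, every finite ball in Λ lies in K_v for a proportion at least η/2 of the sites. By Lemma 7.4, this ball has at least cn copies in H, where c > 0 does not depend on its radius. Hence only finitely many rooted galaxies occur in Λ, apart from the exceptional ones.

Choose a radius that distinguishes them. Delete the finitely many flags whose slightly larger balls are of another type, and take a macroscopic component. ∎

**Theorem 7.6.** *Neither graph has a rigid atom.*

*Proof.* Take M and Ω from Lemma 7.5. By Lemma 4.3, M has proper vertices. Enlarge Ω so that it does not continue as an unmarked copy of M through any boundary galaxy. If M has one end, we fill in finite holes. If it has two ends, we prolong the strip for as long as possible. Continuation of the graph implies continuation of the map, since translates of faces remain induced and non-separating.

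By (G2), the galaxies of H which have an end of M but are not isomorphic to M form a null set E. Let v ∈ Ω be a typical proper vertex. In particular, v′ is not in E.

The vertex v′ does not attach to another galaxy inside Ω. Otherwise its galaxy would be M, and σ_v would give a proper embedding of M° into itself fixing a vertex. This is impossible by counting balls. So, by Lemma 7.2, each of the at most two parts of Ω outside the galaxy of v lies in a set K_v, apart from finitely many flags.

Let b be a flag far along an end of Ω in a boundary galaxy. By Lemma 7.4, σ_v(b) lies in the null set E only for a null set of v. Hence:

> (∗) For almost every proper v ∈ Ω, each end of Ω at its boundary is mapped by σ_v into a galaxy isomorphic to M.

By the choice of Ω, each such galaxy contains v′. Let P be the union of G and H along σ_v. Whether or not Ω has a boundary, it closes up in P to a map that is locally M everywhere. This map is attached to the rest of P only at hubs.

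Suppose that M has one end. Being planar, periodic and amenable, it is a doubly periodic tessellation of the plane [2]. The closed map is then a torus or a Klein bottle of infinite face-width. It stays non-planar when one vertex is deleted [17], a contradiction.

So M has two ends, and the closed map is a ring. A central translation of M induces a rotation of the ring. Choose it to fix the hubs, so that it extends to an automorphism of P. Its orbits on the ring are macroscopic, and H = P−v.

Exchange the names of G and H. We now have G = P−x, where x is a proper vertex of the ring. The ring minus a finite neighbourhood of x is a region Ω as in Lemma 7.5. Statement (∗) applies to it, since its proof did not use maximality.

Choose a typical v in the orbit of x. Then P−v ≅ G, and σ_v is an induced embedding of (P−v)−x into H. By (∗), it agrees on an end with an isomorphism of the galaxy of x. This contradicts Lemma 7.3. ∎

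## 8. The reconstruction theorem

Neither graph now has dust, chains or atoms. So almost every vertex lies in arbitrarily small macroscopic limbs and in no macroscopic cut. Its deletion leaves the ends of these limbs joined, and creates no new macroscopic cut.

We work in the block tree if there is a macroscopic cut vertex, and otherwise in the Tutte tree of the central block. A *side* is the part of the graph on one side of an edge of this tree, with its cut as boundary. A *stem* is a macroscopic side of measure at most 1/2 which contains no smaller side of the same measure.

Every macroscopic side contains a stem, since there are no chains. Stems of equal measure are disjoint apart from their boundaries, so there are finitely many of them. Let G^A be the graph obtained by detaching a stem A and reattaching it with its boundary reversed.

**Lemma 8.1.** *Every type of stem occurs equally often in G and in H. Moreover, H ≅ G^A for every stem A of G.*

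*Proof.* Let B be a stem, or the complement of a stem, with its boundary. Let e(B,Y) be its number of occurrences in that role. Sum the number of occurrences of B over all cards of Y. Up to o(n), the sum is
$$(n-|B|)\,e(B,Y)+\sum_{B^+}c(B^+,B)\,e(B^+,Y).$$
Here B⁺ ranges over the finitely many strictly larger types of the same measure. The coefficient c(B⁺,B) counts the vertices whose deletion turns B⁺ into B, ignoring detached components.

The sum is the same for G and H, and n−|B| is macroscopic. By downward induction on |B|, we get e(B,G) = e(B,H).

Applied to the complement of A, this shows that H arises from G by replacing A with a stem A′ of the same size. Applied to A, it shows that A′ ≅ A. Since H ≇ G, the isomorphism reverses the boundary. ∎

**Theorem 8.2.** *There is an integer n₀ such that every planar graph with at least n₀ vertices is reconstructible.*

*Proof.* Otherwise Theorem 1.1 gives infinitely many pairs of non-isomorphic planar graphs with equal decks, and Sections 2–7 apply.

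A stem with one boundary vertex would give H ≅ G by Lemma 8.1. So we are working in a Tutte tree. Take a stem A. Its top node has no mass, so at least two macroscopic branches leave this node inside A. Choose stems A₁ and A₂ in two of them.

Write Ā for A with its boundary reversed. Below, isomorphisms respect the order of the boundary. We have A ≇ Ā. Since G^{A_i} ≅ H, Lemma 8.1 gives A^{A_i} ≅ Ā for i = 1, 2.

*Case 1: the top node is a torso.* The isomorphism A^{A_i} ≅ Ā induces an automorphism γ_i of the torso which reverses the boundary edge. It matches the bundles of A at every position except the position ω_i containing A_i. Since γ_i is an involution, it fixes ω_i. Also γ₁ ≠ γ₂, so the torso is not a cycle.

By Lemma 2.2, γ₁ and γ₂ commute. As γ₁ matches the bundle at ω₂, the automorphism γ₂ fails to match the bundle at γ₁(ω₂). Hence γ₁ fixes ω₂. Likewise γ₂ fixes ω₁. One of γ₁, γ₂ is therefore a half-turn fixing three positions, contrary to Lemma 2.2.

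*Case 2: the top node is a Tutte pair.* Let Δ be the formal sum of [C]−[C̄] over the components C of A. Let C₁ be the component containing A₁. From A^{A₁} ≅ Ā we get
$$\Delta=[C_1]-[\bar C_1]\ne0 .$$
The same equation holds for every macroscopic component, since each contains a stem. So all of them are isomorphic to C₁, and there are at least two. Then the coefficient of [C₁] in Δ is at least 2, a contradiction. ∎
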